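\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cH{\mathcal{H}}
\newcommand\cV{\mathcal{V}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\ch{\operatorname{ch}}
\newcommand\rk{\operatorname{rk}}
\newcommand\rank{\operatorname{rank}}
\newcommand\tr{\operatorname{tr}}
\newcommand\pr{\operatorname{pr}}
\newcommand\NS{\operatorname{NS}}
\newcommand\End{\operatorname{End}}

\begin{document}
\title{The Hyperfinite Factor Is Not Linear Sofic}
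\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A complex algebra is \emph{linear sofic} if it embeds in an ultraproduct of matrix algebras formed with the normalized rank metric (Arzhantseva and P\u{a}unescu 2017). To ask which finite von Neumann algebras are linear sofic is to pose Connes's embedding problem with the rank in place of the Hilbert--Schmidt norm. The original problem has a negative answer (Ji et al.\ 2020), but it is trivial for the hyperfinite II$_1$ factor $R$, which is a limit of matrix algebras.

Many dense subalgebras of $R$ are linear sofic. Indeed, the group algebra of any sofic group is linear sofic (Elek and Szab\'o 2004), and so is its regular closure in the ring of affiliated operators (Elek 2013 for amenable groups; Jaikin-Zapirain 2019 in general). In the other direction, Greenfeld has constructed a stably finite algebra that is not linear sofic. As far as I know, the question has remained open for $R$ itself, and for the familiar nuclear $C^*$-algebras inside it.

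We prove that $R$ is not linear sofic, and hence that no II$_1$ factor is (Corollary 1.2). Neither is the CAR algebra, nor any irrational rotation algebra (Theorem 1.3). The obstruction is geometric. A rank approximation of a certain noncommutative torus would produce vector bundles on a product of four CM elliptic curves, and these bundles would violate the Bogomolov inequality for a transcendental K\"ahler class.

Section 1 contains the statements and Section 2 the proofs. Two lemmas on complexes of line bundles are deferred to Appendix A, and the analysis to Appendix B.

\section{Statements}

Algebras are over $\C$, and algebras and homomorphisms are unital unless we say otherwise.

Let $(N_n)$ be a family of positive integers indexed by a set with an ultrafilter. All limits in $n$ are taken along the ultrafilter, and $a_n=o(N_n)$ means that $\lim a_n/N_n=0$. The \emph{rank ultraproduct} attached to these data is
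\[
\cM=\prod_n M_{N_n}(\C)\Big/\{(x_n)\mid \rank x_n=o(N_n)\}.
\]
It carries the rank function $\rk(x)=\lim(\rank x_n)/N_n$. Idempotents of $\cM$ lift to families of idempotents, so a nonzero corner $e\cM e$ is again a rank ultraproduct.

A \emph{rank approximation} of an algebra is a homomorphism from it to some rank ultraproduct. No continuity is required, and no compatibility with an involution or a trace. A linear sofic algebra is one that has an injective rank approximation.

An algebra has a rank approximation if and only if it satisfies the following condition.
\begin{quote}
$(*)$ If noncommutative polynomials $f_1,\dots,f_m$ have a common zero in the algebra, then for each $\varepsilon>0$ there are an $N$ and a tuple $x$ of $N\times N$ matrices with $\sum_j\rank f_j(x)<\varepsilon N$.
\end{quote}
For the necessity, lift the image of the common zero to matrices. For the sufficiency, apply $(*)$ to the finite subsets of a presentation of the algebra, and pass to an ultraproduct.

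Let $A_\alpha$ be the universal $C^*$-algebra on two unitaries with $uv=e^{2\pi i\alpha}vu$, and let
\[
A=A_{\sqrt3}\otimes A_{\sqrt3}\qquad\text{($C^*$-tensor product).}
\]

\begin{theorem}
The algebra $A$ has no rank approximation.
\end{theorem}

\begin{corollary}
A von Neumann algebra has a rank approximation if and only if it has a nonzero direct summand that is finite of type I. If its predual is separable, it is linear sofic if and only if it is itself finite of type I. In particular, no II$_1$ factor is linear sofic.
\end{corollary}

Let $\cZ$ be the Jiang--Su algebra. A $C^*$-algebra $D$ is \emph{$\cZ$-stable} if $D\cong D\otimes\cZ$. Examples are the infinite-dimensional simple AF algebras, such as the CAR algebra (Jiang and Su 1999), and the $A_\alpha$ with $\alpha$ irrational (Toms and Winter 2008).

\begin{theorem}
No unital $\cZ$-stable $C^*$-algebra has a rank approximation.
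\end{theorem}

\begin{corollary}
There are noncommutative polynomials $f_1,\dots,f_m$ and an $\varepsilon>0$ such that the $f_j$ have a common zero in the CAR algebra, whereas
\[
\rank f_1(x)+\dots+\rank f_m(x)\geq\varepsilon N
\]
for every $N$ and every tuple $x$ of complex $N\times N$ matrices.
\end{corollary}

Thus there is a linear inequality among ranks that holds for complex matrices of all sizes and fails for the Murray--von Neumann rank in $R$. Note that the equations $f_j=0$ can be solved by bounded tuples of matrices to any desired accuracy in the operator norm.

\subsection*{The abelian fourfold}

Let $\rho=e^{2\pi i/3}$, and let
\[
C_1=C_2=\C/\Z[i],\qquad C_3=C_4=\C/\Z[\rho],\qquad X=C_1\times C_2\times C_3\times C_4.
\]
Write $X=\C^4/\Lambda$, and fix a very ample line bundle $H$ on $X$. The group $\Gamma=\mu_4\times\mu_3$ acts on $X$, the first factor by scalars on $C_1\times C_2$ and the second by scalars on $C_3\times C_4$.

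We identify a hermitian matrix $(a_{jk})$ with the form $\frac i2\sum a_{jk}\,dz_j\wedge d\bar z_k$ and with its cohomology class. As $C_1$ and $C_3$ are not isogenous, every element of $\NS(X)$ is block diagonal with two blocks of size $2$. In particular, it is fixed by $\Gamma$. Let
\[
\theta_0=\begin{pmatrix}0&I_2\\ I_2&0\end{pmatrix},\qquad \theta=t\theta_0,
\]
where $t$ is an even positive integer. Call a line bundle $G$ on $X$ \emph{$\theta$-positive} if $c_1(G)+\theta$ is positive definite. The element $(-1,1)$ of $\Gamma$ sends $\theta$ to $-\theta$, so $c_1(G)-\theta$ is then positive definite too.

\begin{proposition}
Suppose that $A$ has a rank approximation, with matrix sizes $N_n$. Then, for each $t$, there are vector bundles $E_n$ on $X$ and positive integers $\nu$ and $k$ such that
\begin{enumerate}
\item $\lim\ch(E_n)/N_n=\nu\sum_{g\in\Gamma}\exp(g^*\theta)$ in $H^*(X,\mathbb{R})$;
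\item $h^i(E_n\otimes G)$ and $h^i(E_n^\vee\otimes G)$ are $o(N_n)$ for each $\theta$-positive line bundle $G$ and each $i>0$;
\item $E_n\otimes H^k$ and $E_n^\vee\otimes H^k$ are globally generated for all $n$.
\end{enumerate}
\end{proposition}

\begin{proposition}
If $t$ is sufficiently large, then no family of vector bundles on $X$ satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}.
\end{proposition}

\begin{remark}
(a) The device of applying the Bogomolov inequality to a K\"ahler class that is chosen freely within $H^{1,1}$, in order to exclude Chern classes, is taken from Voisin 2002. Line bundles on a universal cover on which the deck group acts only projectively appear in Gromov 1991, and the modules of Appendix B are Fock space versions of the Heisenberg modules of Connes and Rieffel (see Rieffel 1988).

(b) Theorem 1.3 and Corollary 1.4 use an embedding theorem from the classification theory of $C^*$-algebras. The other results do not.

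(c) The proof is specific to complex matrices. It says nothing about ring homomorphisms to rank ultraproducts over fields of positive characteristic.
\end{remark}

\section{Proofs}

\subsubsection*{Proof of 1.1}

Combine 1.5 and 1.6, which are proved below.

\subsubsection*{Proof of 1.2}

The weak closure of $A$ in the representation defined by its trace is $R$. A von Neumann algebra with no finite type I summand is the sum of an algebra of type II$_1$ and a properly infinite algebra, and so it contains $R$ unitally. By 1.1, it has no rank approximation. On the other hand, an algebra with a summand $M_d(C(Y))$ has a $d$-dimensional representation. This proves the first assertion.

Every nonzero summand of a linear sofic algebra has a rank approximation, with values in a corner. Hence a linear sofic von Neumann algebra is finite of type I. Conversely, a finite type I algebra with separable predual has the form $\prod_dM_d(C(Y_d))$, and it has a faithful normal trace. The corresponding Murray--von Neumann rank is positive on nonzero elements, and it is an integral of the normalized ranks in the point evaluations. On any finite set of elements, it can be approximated by the normalized rank in a finite direct sum of point evaluations. An ultraproduct of these representations is injective.

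\subsubsection*{Proofs of 1.3 and 1.4}

It suffices to prove 1.3 for $\cZ$. We use the following case of the existence theorem for embeddings (Carri\'on et al.\ 2023).
\begin{quote}
Let $D$ be a unital separable nuclear $C^*$-algebra that satisfies the universal coefficient theorem and has a faithful tracial state. If $K_0(D)=\Z[1_D]$ and $K_1(D)=0$, then $D$ embeds unitally in $\cZ$.
\end{quote}
This applies to the unitization $D$ of the cone $C_0((0,1])\otimes A$, which is homotopy equivalent to $\C$. Regard $D$ as a subalgebra of $\cZ$, and suppose that $\varphi\colon\cZ\to\cM$ is a rank approximation. It is injective because $\cZ$ is simple.

Let $x$ be the coordinate on $(0,1]$. For $s>0$ and $a\in A$, put
\[
y=\varphi(x^s\otimes1),\qquad \tilde a=\varphi(x^s\otimes a),\qquad \delta=\rk y-\rk y^2.
\]
The number $\rk y$ is a positive nonincreasing function of $s$, and $\rk y^2$ is its value at $2s$. Therefore $\delta/\rk y\to0$ as $s\to0$.

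Choose an idempotent $e$ with $e\cM=y\cM$. Each $\tilde a$ commutes with $y$, so $\tilde ae\in e\cM e$, and
\[
(\tilde ae)(\tilde be)=(ye)(\widetilde{ab}\,e).
\]
Since $\rk(ye)=\rk y^2$, there is a unit $w$ of $e\cM e$ with $\rk(w-ye)\le\delta$. Its commutator with $\tilde ae$ has rank at most $2\delta$. The linear map $\psi(a)=w^{-1}\tilde ae$ therefore satisfies
\[
\rk(\psi(1)-e)\le\delta,\qquad \rk\bigl(\psi(a)\psi(b)-\psi(ab)\bigr)\le3\delta.
\]
On normalizing ranks in $e\cM e$ and letting $s\to0$, we find that $A$ satisfies $(*)$. This contradicts 1.1, and proves 1.3. Corollary 1.4 is the failure of $(*)$ for the CAR algebra.

\subsubsection*{Proof of 1.5}

Let $B$ be the noncommutative torus of Appendix B, with its canonical trace $\tau$. It is the universal $C^*$-algebra on unitaries indexed by a basis of $\Lambda$, with commutators $e^{\pm2\pi i\theta(\lambda,\mu)}$; the common sign plays no role. With $z_j=x_j+iy_j$,
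\[
\theta_0=\sum_{j=1,2}(dx_j\wedge dy_{j+2}+dx_{j+2}\wedge dy_j).
\]
Use the basis $1,i$ in each of the first two factors and $1,\rho$ in each of the last two. Since $t$ is even, $\theta$ takes integer values on all pairs of basis vectors, except for the two pairs $(1,\rho)$ in the factors $(j,j+2)$, where its value is $(t/2)\sqrt3$. Send these two pairs of generators to the pairs $(u^{\pm t/2},v)$ in the two factors of $A$, and the other generators to $1$. This defines a homomorphism $B\to A$. Hence $B$ has a rank approximation $\varphi$ with matrix sizes $N_n$.

\smallskip
\emph{From modules to vector spaces.}
Let $\cV$ be the following $\C$-linear category. An object is a family $W=(W_n)$ of vector spaces with $\dim W_n/N_n$ bounded. A morphism is a family of linear maps, taken modulo the families of rank $o(N_n)$. The number $\dim W=\lim\dim W_n/N_n$ depends only on the isomorphism class of $W$. Idempotents split in $\cV$, because $\ker e_n\oplus\ker(1-e_n)$ has codimension $\rank(e_n^2-e_n)$. Therefore $\varphi$ defines a $\C$-linear additive functor $F$ from finitely generated projective $B$-modules to $\cV$, with $F(B)=(\C^{N_n})$.

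We claim that
\begin{equation}\label{dim}
\dim F(M)=\tau(M)
\end{equation}
for every such module $M$. Both sides extend to homomorphisms $K_0(B)\to\mathbb{R}$ sending $[B]$ to $1$. Because $\theta$ is not rational, every element of $K_0(B)$ of positive trace is the class of a projective module (Rieffel 1988, Theorem 6.1). Thus, if $\xi\in K_0(B)$ and $\tau(\xi)>p/q$ with $q>0$, then $q\xi-p[B]$ is the class of a module, and so $\dim F(\xi)\ge p/q$. On applying this to $\pm[M]$, we obtain \eqref{dim}.

\smallskip
\emph{Construction of complexes.}
Let $\Delta_g=\{(x,gx)\}\subset X\times X$. Lemma A.1 provides a bounded complex
\[
P\simeq\bigoplus_{g\in\Gamma}\cO_{\Delta_g}^{\oplus\nu},\qquad P^i=\bigoplus_{\alpha\in I_i}L_\alpha\boxtimes L'_\alpha,
\]
in which $L_\alpha$ and $L'_\alpha$ are line bundles and $L_\alpha$ is $\theta$-positive. The components of its differential have the form
\[
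\sum_l f_{\beta\alpha l}\otimes f'_{\beta\alpha l},\qquad f_{\beta\alpha l}\colon L_\alpha\to L_\beta,\quad f'_{\beta\alpha l}\colon L'_\alpha\to L'_\beta.
\]
Let $\Phi$ be the functor of Proposition B.1, from sums of $\theta$-positive line bundles to projective $B$-modules. Write $F\Phi(L_\alpha)=(W_{\alpha,n})$, and choose linear maps $f_{\beta\alpha l,n}$ representing $F\Phi(f_{\beta\alpha l})$. We obtain bundles and maps
\[
K_n^i=\bigoplus_{\alpha\in I_i}W_{\alpha,n}\otimes L'_\alpha,\qquad d_n=\Bigl(\sum_lf_{\beta\alpha l,n}\otimes f'_{\beta\alpha l}\Bigr)_{\beta,\alpha}.
\]

Expand $d_n^2$ in fixed bases of the spaces of maps between the $L'_\alpha$. Since $P$ is a complex, the finitely many coefficients are linear maps of rank $o(N_n)$. Let $W'_{\alpha,n}\subset W_{\alpha,n}$ be the smallest system of subspaces that contains their images and is stable under the $f_{\beta\alpha l,n}$. These maps raise the degree $i$, so there are only finitely many composites of them, and $\dim W'_{\alpha,n}=o(N_n)$. Replace $W_{\alpha,n}$ with $W_{\alpha,n}/W'_{\alpha,n}$. This changes nothing in $\cV$, and it makes each $K_n$ a complex. By \eqref{dim} and B.1(a),
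\begin{equation}\label{chK}
\begin{split}
\lim\frac{\ch(K_n)}{N_n}&=\sum_i(-1)^i\sum_{\alpha\in I_i}\Bigl(\int_Xe^\theta\ch(L_\alpha)\Bigr)\ch(L'_\alpha)\\
&=\pr_{2*}\bigl(\pr_1^*e^\theta\cdot\ch(P)\bigr)=\nu\sum_{g\in\Gamma}\exp(g^*\theta).
\end{split}
\end{equation}

\smallskip
\emph{Their cohomology.}
Let $G$ be a line bundle on $X$. Choose a Koszul coresolution $G\to G^\bullet$ (Appendix A) so positive that all the $L'_\alpha\otimes G^j$ are sums of ample line bundles, and let
\[
Q=\pr_{1*}(P\otimes\pr_2^*G^\bullet).
\]
Its terms are sums of the bundles $L_\alpha\otimes H^0(L'_\alpha\otimes G^j)$, and it is isomorphic in $D^b(X)$ to $\bigoplus_g(g^*G)^{\oplus\nu}$. The hypercohomology of $K_n\otimes G$ is computed by the total complex of the spaces $W_{\alpha,n}\otimes H^0(L'_\alpha\otimes G^j)$, and this family of complexes represents $F\Phi(Q)$.

Suppose that the identity map of $\Phi(Q^i)$ has the form $dh+h'd$. Then the same identity holds in the $n$th complex up to a map of rank $o(N_n)$. Every cocycle of degree $i$ is cohomologous to its image under that map, so $h^i(K_n\otimes G)=o(N_n)$.

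Now let $G$ be $\theta$-positive. As $c_1(g^*G)=c_1(G)$, we can apply B.1(b) both to $G$ and to $G^{-1}$. Together with Serre duality, it gives
\begin{equation}\label{vanK}
h^i(K_n\otimes G)=o(N_n),\qquad h^i(K_n^\vee\otimes G)=h^{4-i}(K_n\otimes G^{-1})=o(N_n)
\end{equation}
for $i\neq0$. All high powers of $H$ are $\theta$-positive, so Lemma A.2 applies to $(K_n)$. It yields vector bundles $E_n$ satisfying (c), and they inherit (a) and (b) from \eqref{chK} and \eqref{vanK}.

\subsubsection*{Proof of 1.6}

Let $s=3/4$, and consider the K\"ahler class
\[
\omega=\begin{pmatrix}I_2&sI_2\\ sI_2&I_2\end{pmatrix}.
\]
For a hermitian matrix $\eta$, simultaneous diagonalization gives
\begin{equation}\label{int}
\eta\cdot\omega^3=\frac{\omega^4}{4}\tr M,\qquad \eta^2\cdot\omega^2=\frac{\omega^4}{12}\bigl((\tr M)^2-\tr M^2\bigr),
\end{equation}
where $M$ is the matrix product $\omega^{-1}\eta$. If $\eta$ is block diagonal, then $\tr M=(1-s^2)^{-1}\tr\eta$. Hence there are constants $a_j>0$ such that
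\begin{equation}\label{deg}
\eta\cdot\omega^3=\sum_{j=1}^4a_j\,(\eta\cdot C_j)\qquad\text{for all }\eta\in\NS(X).
\end{equation}
Put $b=2\sum a_j$. It does not depend on $t$.

Suppose that $(E_n)$ satisfies (a), (b) and (c), and let $r_n$ be the rank of $E_n$. By (a), $\lim r_n/N_n=12\nu$. We compute $\ch_2(E_n)\cdot\omega^2$ asymptotically, and then bound it from above.

\smallskip
\emph{The second Chern character.}
As $g$ runs over $\Gamma$, the class $g^*\theta_0$ runs over the matrices
$\left(\begin{smallmatrix}0&\zeta\\ \bar\zeta&0\end{smallmatrix}\right)\otimes I_2$ with $\zeta^{12}=1$. For such a class, $M=M_0\otimes I_2$ with
\[
\tr M_0=-\frac{2s\operatorname{Re}\zeta}{1-s^2},\qquad \det M_0=-\frac1{1-s^2}.
\]
Therefore
\[
(\tr M)^2-\tr M^2=2(\tr M_0)^2+4\det M_0=\frac{8s^2(\operatorname{Re}\zeta)^2-4(1-s^2)}{(1-s^2)^2}.
\]
The mean of $(\operatorname{Re}\zeta)^2$ is $1/2$, and so (a) and \eqref{int} give
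\begin{equation}\label{ch2}
\lim\frac{\ch_2(E_n)\cdot\omega^2}{r_n}=\kappa t^2,\qquad \kappa=\frac{(2s^2-1)\,\omega^4}{6(1-s^2)^2}>0.
\end{equation}

\smallskip
\emph{Degrees of quotients and subsheaves.}
Let $D_l\subset X$ be the divisor on which the $l$th coordinate is zero, so that $C_j=\bigcap_{l\ne j}D_l$. For $j\in\{1,2\}$, let
\[
G=\cO(2D_1+2D_2+cD_3+cD_4);
\]
for $j\in\{3,4\}$, interchange $2$ and $c$. In either case $G$ has degree $2$ on $C_j$. When $c$ is large, $G(-\sum_{l\in J}D_l)$ is $\theta$-positive for every $J\subset\{1,2,3,4\}$. The Koszul resolution of $\cO_{C_j}$ and (b) give
\[
h^1(C_j,E_n\otimes G)\le\sum_{J\not\ni j}h^{1+|J|}\Bigl(E_n\otimes G\bigl(-\textstyle\sum_{l\in J}D_l\bigr)\Bigr)=o(N_n).
\]

Let $Q$ be a torsion-free quotient of $E_n$. It is locally free along a general translate $C$ of $C_j$. By Riemann--Roch on the elliptic curve $C$, and by semicontinuity,
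\[
c_1(Q)\cdot C_j+2\rank Q\ge-h^1(C,Q\otimes G)\ge-h^1(C,E_n\otimes G)\ge-h^1(C_j,E_n\otimes G).
\]
If $S$ is a saturated subsheaf of $E_n$, then $(S|_C)^\vee$ is a quotient of $E_n^\vee|_C$ for general $C$, and the same argument applies to it. In view of \eqref{deg}, there are numbers $\varepsilon_n=o(N_n)$ such that
\begin{equation}\label{slopes}
c_1(Q)\cdot\omega^3\ge-b\rank Q-\varepsilon_n,\qquad c_1(S)\cdot\omega^3\le b\rank S+\varepsilon_n
\end{equation}
for all such $Q$ and $S$.

\smallskip
\emph{The Bogomolov inequality.}
Refine the Harder--Narasimhan filtration of $E_n$ with respect to $\omega$ to a filtration whose quotients $Q_m$ are torsion-free and $\omega$-stable. Let $q_m$ be the rank of $Q_m$, and let $\mu_m=c_1(Q_m)\cdot\omega^3/q_m$. Apply \eqref{slopes} to the subsheaf formed by the factors of slope $>b$ and to the quotient formed by those of slope $<-b$. This gives
\[
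\sum_mq_m\max(|\mu_m|-b,0)\le2\varepsilon_n.
\]
By (c), $|\mu_m|\le b'$ for all $m$, where $b'=k\,c_1(H)\cdot\omega^3$ does not depend on $n$. Hence
\begin{equation}\label{L2}
\sum_mq_m\mu_m^2\le b^2r_n+2(b+b')\varepsilon_n.
\end{equation}

A stable reflexive sheaf of rank $q$ on a compact K\"ahler fourfold satisfies $(c_1^2-2q\ch_2)\cdot\omega^2\ge0$ (Bando and Siu 1994). The same holds for a stable torsion-free sheaf, because passing to the double dual can only increase $\ch_2\cdot\omega^2$. With the Hodge index theorem, this gives
\[
\ch_2(Q_m)\cdot\omega^2\le\frac{c_1(Q_m)^2\cdot\omega^2}{2q_m}\le\frac{q_m\mu_m^2}{2\omega^4}.
\]
Sum over $m$, divide by $r_n$, and use \eqref{ch2} and \eqref{L2}. The result is
\[
\kappa t^2\le\frac{b^2}{2\omega^4}.
\]
As $\kappa$, $b$ and $\omega$ do not depend on $t$, this is false for large $t$.

\appendix

\section{Complexes of Line Bundles}

Let $Y$ be a smooth projective variety of dimension $d$ with a very ample line bundle $H$, and choose $d+1$ sections of $H$ with no common zero. The Koszul complex of their $k$th powers is a finite resolution of $\cO_Y$ by sums of the bundles $H^{-jk}$, $1\le j\le d+1$. Its dual is a coresolution by sums of the $H^{jk}$. By tensoring with these, we can make the terms of a bounded complex of vector bundles as negative or as positive as we wish, without changing its isomorphism class in $D^b(Y)$.

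\begin{lemma}
For some $\nu>0$, the sheaf $\bigoplus_{g\in\Gamma}\cO_{\Delta_g}^{\oplus\nu}$ is isomorphic in $D^b(X\times X)$ to a bounded complex whose terms are finite sums of line bundles $L\boxtimes L'$ with $L$ $\theta$-positive.
\end{lemma}

\begin{proof}
The positivity can be arranged at the end with a Koszul coresolution on the first factor, so we ignore it.

Let $\mathcal{C}$ be the full subcategory of objects isomorphic to bounded complexes of sums of line bundles $L\boxtimes L'$. It is triangulated. Indeed, given a morphism between two such complexes, we may make the source so negative that there are no higher Ext groups from its terms to those of the target. The morphism is then represented by a map of complexes, and the cone of that map lies in $\mathcal{C}$. As $\mathcal{C}$ contains all powers of an ample line bundle, every object of $D^b(X\times X)$ is a direct summand of an object of $\mathcal{C}$.

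For a strictly full triangulated subcategory with this last property, an object belongs to the subcategory if and only if its class in $K_0$ lies in the image of $K_0$ of the subcategory (Thomason 1997, Theorem 2.1). The Chern character identifies $K_0\otimes\Q$ with the rational Chow ring, and it sends $\cO_{\Delta_g}$ to $[\Delta_g]$. It therefore suffices to show that $\sum_g[\Delta_g]$ is a polynomial, over $\Q$, in divisor classes pulled back from the two factors.

This cycle is the product of the corresponding cycles for $(S,m)=(C_1\times C_2,4)$ and $(S,m)=(C_3\times C_4,3)$. In either case, let
\[
e=\frac1m\sum_{g\in\mu_m}[\Delta_g]\in CH^2(S\times S)_\Q.
\]
An element $\zeta$ of $\mu_m$ acts on $H^{p,q}(S)$ as $\zeta^{p-q}$. Since $m\ge3$, the projector $e$ cuts out $H^0\oplus H^{1,1}\oplus H^4$. Moreover, $H^{1,1}$ is spanned by divisors, because $S$ has Picard number $4$.

Choose symmetric $\Q$-divisor classes $\xi_j$ and $\xi'_j$ that form dual bases of $\NS(S)_\Q$. They are fixed by $\mu_m$ in the rational Chow group, and so is the class $[0]$ of the origin, which is a product of two divisors. Hence
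\[
e'=[0]\times[S]+[S]\times[0]+\sum_j\xi_j\times\xi'_j
\]
is a projector with $ee'=e'e=e'$, and $e-e'$ is a homologically trivial projector. A homologically trivial self-correspondence of an abelian variety is nilpotent (Kimura 2005). Therefore $e=e'$.
\end{proof}

Let $(K_n)$ be a family of objects of $D^b(X)$. An \emph{elementary modification} replaces $K_n$ with the cone of a morphism $W_n\otimes H^l[j]\to K_n$, or with the fibre of a morphism $K_n\to W_n\otimes H^l[j]$. Here $l$ and $j$ do not depend on $n$, and $W_n$ is a vector space of dimension $o(N_n)$. Such a modification changes $\ch(K_n)$ by $o(N_n)$. It also changes $h^i(K_n\otimes G)$ and $h^i(K_n^\vee\otimes G)$ by $o(N_n)$ for each fixed line bundle $G$. We write $K(l)$ for $K\otimes H^l$.

\begin{lemma}
Let $(K_n)$ be a family of complexes of vector bundles on $X$, all lying in one bounded range of degrees. Suppose that there is a $k_0>0$ such that $h^i(K_n(l))$ and $h^i(K_n^\vee(l))$ are $o(N_n)$ for each $i>0$ and $l\ge k_0$. Then finitely many elementary modifications turn $(K_n)$ into a family of vector bundles $E_n$ such that $E_n(k)$ and $E_n^\vee(k)$ are globally generated, for some $k$ independent of $n$.
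\end{lemma}

\begin{proof}
Say that $K$ has \emph{property $(i,k)$} if $H^j(X,K(l))=0$ for all $j>i$ and $l\ge k$. Suppose that it does. The Koszul complex on five sections of $H$ shows that
\[
H^i(X,K(l))\otimes H^0(X,H)\to H^i(X,K(l+1))
\]
is surjective for $l\ge k+4$, because the obstructions lie in the groups $H^{i+p}(X,K(l-p))$ with $1\le p\le4$. Let $W=H^i(X,K(k+4))$. The evaluation map
\[
W\otimes H^{-k-4}[-i]\to K
\]
is then surjective on $H^i$ after any twist by $l\ge k+5$, and after such a twist its source has cohomology only in degree $i$. Its cone therefore has property $(i-1,k+5)$.

For some $i$, all the $K_n$ have property $(i,k_0)$. Apply the construction repeatedly, as long as $i>0$. By the hypothesis, which is preserved at each step, these are elementary modifications. We arrive at a family $(K'_n)$ with property $(0,k')$ for some $k'>0$.

Now do the same to the duals of the $K'_n$, and let $E_n$ be the dual of the result. Then $E_n^\vee$ has property $(0,k'')$ for some $k''$. Moreover, $E_n$ is obtained from $K'_n$ by successive extensions with objects $W^\vee\otimes H^l[i-1]$, where $l>0$ and $i\ge1$. These objects have property $(0,k')$, and so $E_n$ has it too.

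By Serre's theorems, neither $E_n$ nor $E_n^\vee$ has a nonzero cohomology sheaf in positive degree. Hence every derived fibre of $E_n$ is concentrated in degree $0$, and $E_n$ is a vector bundle. The last assertion follows from Castelnuovo--Mumford regularity, with $k=\max(k',k'')+4$.
\end{proof}

\section{Fock Spaces as Projective Modules}

Let $\cN$ be the trivial holomorphic line bundle on $\C^4$ with the metric
\[
|1|^2=\exp\Bigl(-\pi\sum\theta_{jk}z_j\bar z_k\Bigr).
\]
Its Chern form is $\theta$. Each translation $\lambda\in\Lambda$ lifts to a holomorphic isometry $T_\lambda$ of $\cN$; we take $T_0=1$. Then $T_\lambda T_\mu=\sigma(\lambda,\mu)T_{\lambda+\mu}$ for a $2$-cocycle $\sigma$, and the commutator of $T_\lambda$ and $T_\mu$ is $e^{\pm2\pi i\theta(\lambda,\mu)}$. Define unitaries on $\ell^2(\Lambda)$ by
\[
u_\mu\delta_\lambda=\sigma(\lambda,\mu)\delta_{\lambda+\mu}.
\]
Their commutators are the inverses of those of the $T_\mu$. Let $B$ be the $C^*$-algebra they generate, and let $\tau$ be the trace defined by the vector $\delta_0$. Since $\Lambda$ is amenable, $B$ is the universal noncommutative torus with these commutators.

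Part (a) of the next statement is an instance of the twisted form of the $L^2$-index theorem (Atiyah 1976; Gromov 1991). In our situation it can be checked directly.

\begin{proposition}
There is a $\C$-linear additive functor $\Phi$, from finite direct sums of $\theta$-positive line bundles on $X$ to finitely generated projective $B$-modules, with the following properties.
\begin{enumerate}
\item $\tau(\Phi(L))=\int_Xe^\theta\ch(L)$.
\item Let $Q$ be a bounded complex of sums of $\theta$-positive line bundles that is isomorphic in $D^b(X)$ to a sum of line bundles $G_j$. Suppose that the classes $\theta+c_1(G_j)$ are all positive definite \textup{(}resp.\ all negative definite\textup{)}. Then, for $i\ne0$ \textup{(}resp.\ $i\ne4$\textup{)}, the identity map of $\Phi(Q^i)$ has the form $dh+h'd$ with $h$ and $h'$ $B$-linear.
\end{enumerate}
\end{proposition}

\begin{proof}
Give each line bundle on $X$ a metric with translation-invariant Chern form, and use the same letter for its pullback to $\C^4$. Let $L$ be $\theta$-positive, and put $\eta=\theta+c_1(L)$. The square-integrable holomorphic sections of $\cN\otimes L$ form the Fock space $\mathcal{F}(L)$ of the hermitian form $\eta$. The orthogonal projection $\Pi_L$ onto this space has a kernel of pointwise norm
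\begin{equation}\label{kernel}
\det(\eta)\exp\Bigl(-\frac\pi2\,\|z-z'\|_\eta^2\Bigr).
\end{equation}

Let $\cH_L$ be the space of $L^2$ sections of $\cN\otimes L$ over a fundamental parallelotope for $\Lambda$. The map $f\otimes\delta_\lambda\mapsto T_\lambda f$ identifies $\cH_L\otimes\ell^2(\Lambda)$ with the space of $L^2$ sections over $\C^4$. As $\Pi_L$ commutes with the $T_\lambda$, it has an expansion
\[
\Pi_L=\sum_\mu\Pi_{L,\mu}\otimes u_\mu.
\]
By \eqref{kernel}, the $\Pi_{L,\mu}$ are Hilbert--Schmidt operators whose norms are summable. Thus $\Pi_L$ is a projection in $\mathcal{K}(\cH_L)\otimes B$, where $\mathcal{K}$ denotes the compact operators. Its range $\Phi(L)$ in the Hilbert module $\cH_L\otimes B$ is therefore finitely generated and projective, and
\[
\tau(\Phi(L))=\operatorname{Tr}\Pi_{L,0}=\det(\eta)\operatorname{vol}(X)=\int_X\frac{\eta^4}{4!}.
\]

A holomorphic map $f\colon L\to L'$ acts on sections as the bounded operator $f\otimes1$, and $(f\otimes1)\Pi_L=\Pi_{L'}(f\otimes1)\Pi_L$. This makes $\Phi$ a functor, which we extend to direct sums by additivity, and it proves (a). Note that $\Phi(L)\otimes_B\ell^2(\Lambda)=\mathcal{F}(L)$.

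For (b), we compare $\mathcal{F}(Q)$ with a Dolbeault complex. If $V$ is a vector bundle on $X$, let $\Omega^q(V)$ be the Fr\'echet space of smooth $(0,q)$-forms on $\C^4$ with values in $\cN\otimes V$ whose covariant derivatives of all orders are square-integrable. Exact sequences of vector bundles on $X$ split smoothly, so the functor $\Omega^q$ is exact. Hence $\operatorname{Tot}\Omega^\bullet$ preserves quasi-isomorphisms between bounded complexes of vector bundles.

Let $G$ be a line bundle with $\theta+c_1(G)$ definite. Put $q_0=0$ if this class is positive and $q_0=4$ if it is negative. By the Bochner--Kodaira formula, the $\bar\partial$-Laplacian $\square$ is bounded below by a positive constant in each degree $q\ne q_0$. The elliptic estimates are uniform, since $\Lambda$ acts cocompactly, and so $\square^{-1}$ acts continuously on $\Omega^q(G)$ in those degrees. It follows that $\Omega^\bullet(G)$ is exact outside degree $q_0$. Its cohomology in degree $q_0$ is Hausdorff. For $q_0=0$ it is $\mathcal{F}(G)$, and for $q_0=4$ the image of $\bar\partial$ is the kernel of the continuous operator $1-\bar\partial\,\square^{-1}\bar\partial^*$.

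Applied to the terms of $Q$, this shows that $\mathcal{F}(Q)\to\operatorname{Tot}\Omega^\bullet(Q)$ is a quasi-isomorphism. The isomorphism $Q\simeq\bigoplus G_j$ is represented by two quasi-isomorphisms of bounded complexes of vector bundles. Therefore $\mathcal{F}(Q)$ is joined to $\bigoplus\Omega^\bullet(G_j)$ by continuous quasi-isomorphisms of Fr\'echet complexes. By the open mapping theorem, these induce homeomorphisms on cohomology.

Thus the complex of Hilbert spaces $\mathcal{F}(Q)$ is exact outside degree $q_0$, and all its differentials have closed range. For $i\ne q_0$, the operator $\Delta=dd^*+d^*d$ is therefore invertible on $\mathcal{F}(Q^i)$. It belongs to the $C^*$-algebra $\End_B(\Phi(Q^i))$, which acts faithfully on $\mathcal{F}(Q^i)$, so it is invertible in that algebra. As $\Delta$ commutes with $d^*d$, we obtain
\[
1=d\,(d^*\Delta^{-1})+(\Delta^{-1}d^*)\,d.\qedhere
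\]
\end{proof}

\bigskip\centerline{\bf Bibliography.}\medskip

Arzhantseva, G., and P\u{a}unescu, L., Linear sofic groups and algebras, Trans. Amer. Math. Soc. 369, 2285--2310, \textbf{2017}.

Atiyah, M.F., Elliptic operators, discrete groups and von Neumann algebras, Ast\'erisque 32--33, 43--72, \textbf{1976}.

Bando, S., and Siu, Y.-T., Stable sheaves and Einstein--Hermitian metrics. In: Geometry and Analysis on Complex Manifolds, World Scientific, 39--50, \textbf{1994}.

Carri\'on, J., Gabe, J., Schafhauser, C., Tikuisis, A., and White, S., Classifying $*$-homomorphisms I: unital simple nuclear $C^*$-algebras, arXiv:2307.06480, \textbf{2023}.

Elek, G., Connes embeddings and von Neumann regular closures of amenable group algebras, Trans. Amer. Math. Soc. 365, 3019--3039, \textbf{2013}.

Elek, G., and Szab\'o, E., Sofic groups and direct finiteness, J. Algebra 280, 426--434, \textbf{2004}.

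Gromov, M., K\"ahler hyperbolicity and $L_2$-Hodge theory, J. Differential Geom. 33, 263--292, \textbf{1991}.

Jaikin-Zapirain, A., The base change in the Atiyah and the L\"uck approximation conjectures, Geom. Funct. Anal. 29, 464--538, \textbf{2019}.

Ji, Z., Natarajan, A., Vidick, T., Wright, J., and Yuen, H., MIP$^*$=RE, arXiv:2001.04383, \textbf{2020}.

Jiang, X., and Su, H., On a simple unital projectionless $C^*$-algebra, Amer. J. Math. 121, 359--413, \textbf{1999}.

Kimura, S.-I., Chow groups are finite dimensional, in some sense, Math. Ann. 331, 173--201, \textbf{2005}.

Rieffel, M.A., Projective modules over higher-dimensional non-commutative tori, Canad. J. Math. 40, 257--338, \textbf{1988}.

Thomason, R.W., The classification of triangulated subcategories, Compositio Math. 105, 1--27, \textbf{1997}.

Toms, A., and Winter, W., $\cZ$-stable ASH algebras, Canad. J. Math. 60, 703--720, \textbf{2008}.

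Voisin, C., A counterexample to the Hodge conjecture extended to K\"ahler varieties, Int. Math. Res. Not., no. 20, 1057--1075, \textbf{2002}.

\end{document}
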